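# Diffusion of wave packets in a Gaussian random potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a tight binding wave packet in a stationary Gaussian potential on $\mathbb Z^d\times\mathbb R$. Assuming only that the covariance is non-zero and decays rapidly, we prove that the diffusively rescaled square amplitude converges in probability to a non-degenerate heat kernel. This holds in every dimension, at every coupling strength, and in the presence of any bounded ergodic background. No Markov property is required: the potential may be analytic in time, and hence determined by its past.

## 1. Introduction

A random potential that keeps changing in time should make a lattice quantum particle diffuse, because the interference responsible for Anderson localization cannot persist. Nothing in this picture refers to *how* the potential changes, so one expects diffusion whenever correlations decay. The published proofs at arbitrary coupling, however, rely on the Markov property, which supplies fresh randomness at every instant. Smooth noise need have no such supply. A Gaussian process with covariance $e^{-t^2}$, or with bounded spectrum, is analytic in time, and its future is a function of its past.

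We remove the Markov hypothesis for Gaussian potentials. The equation is
$$i\partial_t\psi_t(x)=T\psi_t(x)+\big(u(x,t)+v(x,t)\big)\psi_t(x),\qquad x\in\mathbb Z^d,\tag{1.1}$$
where $T$ is a hopping operator, $u$ is a bounded ergodic background, and $v$ is *any* non-zero stationary Gaussian field with rapidly decaying covariance. We prove that
$$\sum_x e^{ik\cdot x/\sqrt\tau}\,|\psi_{\tau t}(x)|^2\ \xrightarrow{\ \tau\to\infty\ }\ e^{-t\,k\cdot Dk},\qquad D>0.\tag{1.2}$$
The left side is not averaged, and the limit holds in probability.

Earlier work is as follows. White noise potentials were treated in [14]. For Markov potentials, Pillet [15] found a Feynman–Kac formula, and Tcheremchantsev [20] obtained diffusive moments up to logarithms. Kang and Schenker [12] proved the averaged form of (1.2) when the Markov generator has a spectral gap. Static ergodic and periodic backgrounds were added in [16, 17], and [16] conjectures that the averaging is unnecessary.

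Without the Markov property, the closest result we know is that of De Roeck, Fröhlich and Pizzo [6, §1.3]. It gives diffusion in the mean at *small coupling* for Gaussian potentials that are independent from site to site and have exponentially decaying time correlations. The results on thermal baths in [5, 7] are also perturbative, and [1] gives a physical argument for colored noise. The static problem is of a different nature; see [9] and the recently proposed proof [10] at weak disorder.

Our proof extracts from $v$ a band-limited field generated by independent variables. Conjugating by an incoming wave operator makes the dynamics causal in these variables. We then show that an observable with small martingale increments nearly commutes with the scattering generators of all band-limited perturbations. Using superoscillating perturbations to switch the hopping off and on, we prove that these generators act irreducibly. The resulting energy estimate replaces the spectral gap of [12].

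Several ideas are borrowed. The conjugation is a version of Sinai's reduction to one-sided cocycles [18]. The scattering operators play the role of the holonomy group of a compact group extension [4, 8]. We use martingales and resolvents in the manner of [11, 13], Tartar's oscillating test functions [19], and superoscillations [2].

As an example, let $T$ be nearest neighbor hopping and let $u$ be a static i.i.d. potential strong enough to localize. Let $v(x,\cdot)$ be independent stationary Gaussian processes with a smooth spectral density supported in $[-\epsilon,\epsilon]$. Then (1.2) holds, however small $\epsilon$ and the amplitude of $v$ may be.

## 2. Statement of the main result

### 2.1. Assumptions

1. (*Hopping.*) $T$ is self-adjoint and translation invariant on $\ell^2=\ell^2(\mathbb Z^d)$, with $T_{00}=0$. The set $\mathcal Z=\{\zeta:T_{0\zeta}\ne0\}$ is finite and generates $\mathbb Z^d$.
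2. (*Fluctuating potential.*) $v$ is a real, centered, measurable, stationary Gaussian field on $\mathbb Z^d\times\mathbb R$. Its covariance $R(x,t)$ is continuous, is not identically zero, and decays faster than any power of $|x|+|t|$.
3. (*Background.*) $u$ is real, bounded, measurable and independent of $v$. It is stationary and ergodic under the translations of $\mathbb Z^d\times\mathbb R$. It may be static, or zero.

Let $X$ be the position operator, $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\Lambda=\langle X\rangle$. If $V$ is any real potential that is locally integrable in time, the gauge transformation $\exp(i\int_0^tV)$ turns $T+V$ into a bounded Hamiltonian. So there is a unitary propagator $U_V(t,s)$. Commuting powers of $\Lambda$ through $T$ gives
$$\|\Lambda^mU_V(t,s)\Lambda^{-m}\|\le C_m\langle t-s\rangle^m\qquad(m\in\mathbb N),\tag{2.1}$$
with $C_m$ independent of $V$. From now on $V=u+v$ and $U=U_V$.

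### 2.2. Main result

**Theorem 1.** *Under Assumptions 1–3 there is a non-random, positive definite matrix $D$ such that (1.2) holds in $L^2(\mathbb P)$ for all $k\in\mathbb R^d$, all $t\geq0$ and all normalized $\psi_0\in\ell^2$. With $J=i[T,k\cdot X]$,*
$$k\cdot Dk=\lim_{\nu\downarrow0}\int_0^\infty e^{-\nu t}\,\mathbb E\langle J\delta_0,U(0,t)JU(t,0)\delta_0\rangle\,dt.\tag{2.2}$$
*If $\psi_0$ also has finite support, then*
$$\frac1t\sum_xx_ix_j|\psi_t(x)|^2\to2D_{ij}\quad\text{in }L^1(\mathbb P).\tag{2.3}$$

*Remark.* For these potentials, the theorem gives the self-averaging conjectured in [16] as convergence in probability. We do not prove almost sure convergence, and we obtain no explicit bounds on $D$.

*Notation.* Inner products are antilinear in the first entry. We write $\|\cdot\|$ for the operator norm and set $\|Q\|_{[m]}=\|\Lambda^mQ\Lambda^m\|$ and $m_0=2d+4$. The symbol $\|\cdot\|_2$ is the $L^2(\mathbb P)$ norm of a random scalar, vector or Hilbert–Schmidt operator. Let $e_{xy}=|\delta_x\rangle\langle\delta_y|$. A *bond* is an ordered pair $b=(x,y)$ with $y-x\in\mathcal Z$, and $\langle b\rangle=\langle x\rangle$.

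## 3. Augmented space analysis

### 3.1. Splitting the potential

The spectral density $\hat R$ is continuous, even, and positive at some point $(k_0,\omega_0)$. Changing the unit of time, we may suppose $|\omega_0|<\pi$. Let $\Sigma=\Sigma_1\times\Sigma_2$ be the product of a small ball about $k_0$ and a small interval about $\omega_0$. Choose a real even Schwartz function $\phi$ on $\mathbb Z^d\times\mathbb R$ such that $\hat\phi^2\le\hat R$, $\hat\phi$ is supported in $\{|\omega|<\pi\}$, and $\hat\phi$ is a non-zero constant on $\Sigma$.

For $z=(y,n)\in\mathbb Z^{d+1}$ put $\phi_z(x,t)=\phi(x-y,t-n)$, and let $g_z$ be independent standard normal variables. By Poisson summation, $\xi=\sum_zg_z\phi_z$ is stationary in continuous time, with spectral density $\hat\phi^2$. We may therefore write
$$V=\xi+v'+u,$$
where the three terms are independent and $v'$ is stationary Gaussian with rapidly decaying covariance.

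Let $\mathcal F_*$ be generated by $v'$ and $u$, and let $\mathcal F_n$ be generated by $\mathcal F_*$ and the $g_{y,j}$ with $j\le n$. Write $\mathbb E_n=\mathbb E(\,\cdot\,|\mathcal F_n)$ and
$$\xi^{>n}=\sum_{y}\sum_{j>n}g_{y,j}\phi_{y,j},\qquad V^n=V-\xi^{>n}.$$
We call $g_{y,j}$ a *future* variable if $j\geq1$.

Let $\mathcal B$ be the space of real Schwartz functions with Fourier support in $\Sigma\cup(-\Sigma)$. Let $\mathcal B_+$ be the real linear span of the $\phi_{y,n}$ with $n\ge1$.

**Lemma 2.** *For every $p$, each $h\in\mathcal B$ is a limit of elements of $\mathcal B_+$ in the norm $\sum_x\int\langle x\rangle^p\langle t\rangle^p|h|\,dt$.*

*Proof.* Let $f$ be a polynomially bounded function that annihilates $\mathcal B_+$. For each $y$, the function $t\mapsto(f*\phi)(y,t)$ extends to an entire function of exponential type less than $\pi$, and it vanishes at the positive integers. By Carlson's theorem [3, Ch. 9], such a function is zero. Since $h$ is a multiple of $\phi*h$, it follows that $f$ annihilates $h$. Now apply the Hahn–Banach theorem. ∎

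### 3.2. Wave operators

For a real potential $w$ put $[w]_{p,t}=\int_{-\infty}^t\langle s\rangle^p\|w(s)\Lambda^{-1}\|\,ds$. When all these numbers are finite, define
$$\Omega_t[w]=\operatorname*{s-lim}_{s\to-\infty}U_{V^0+w}(t,s)\,U_{V^0}(s,0).$$
By (2.1) and Cook's method, these operators and their adjoints both converge strongly, so $\Omega_t[w]$ is unitary. Duhamel's formula reads
$$\Omega_t[w]-\Omega_t[w']=-i\int_{-\infty}^tU_{V^0+w}(t,s)\,(w-w')(s)\,\Omega_s[w']\,ds.\tag{3.1}$$
Apply (2.1) to (3.1), first with $w'=0$ and then in general. With $p=2m+4$, and with $\#$ denoting either an operator or its adjoint, we get
$$\begin{aligned}\|\Lambda^m\Omega_t[w]^\#\Lambda^{-m-1}\|&\le C\langle t\rangle^p(1+[w]_{p,t}),\\ \|\Lambda^m(\Omega_t[w]-\Omega_t[w'])^\#\Lambda^{-m-2}\|&\le C\langle t\rangle^p(1+[w']_{p,t})\,[w-w']_{p,t}.\end{aligned}\tag{3.2}$$
The constants do not depend on $V^0$.

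We abbreviate $\Omega_t=\Omega_t[\xi^{>0}]$ and $\Omega=\Omega_0$, so that $\Omega_t=U(t,0)\Omega$. The variable $\mathcal G=\sup_{y,\,j\ge1}|g_{y,j}|/(\langle y\rangle\langle j\rangle)$ has all moments and is independent of $\mathcal F_0$. The decay of $\phi$ gives
$$[\xi^{>n}]_{p,t}\le C\,\mathcal G\,\langle t\rangle^{p+5}\langle n\rangle^{-3}\qquad(n\geq0).\tag{3.3}$$

We say that a random operator $Q$ has *size at most $s$* if there are $\mathcal F_n$-measurable operators $Q^n$, $n\geq0$, such that almost surely
$$\mathbb E_0\|Q\|_{[m_0]}^2\le s^2,\qquad\mathbb E_0\|Q-Q^n\|_{[m_0]}^2\le s^2\langle n\rangle^{-6}.$$
The following rule supplies all the size bounds we need.

> Let $Q_0$ be non-random, and let $W,W'$ be finite products of factors $\Omega_t[\xi^{>0}+w]^\#$ with non-random $t$ and $w$. Then, for suitable $m$ and $p$, the size of $WQ_0W'$ is at most $\|Q_0\|_{[m]}$ times a polynomial in the numbers $|t|$ and $[w]_{p,\infty}$.

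To see this, define $Q^n$ by deleting $\xi^{>n}$ in every factor, and use (3.2) and (3.3).

The *scattering generators* are the operators
$$K[w,h]=\int_{\mathbb R}\Omega_t[w]^*\,h(t)\,\Omega_t[w]\,dt.$$
Let $\mathcal W$ consist of the functions $w'+\operatorname{Re}(f(t)e^{ik\cdot x})$, where $w'\in\mathcal B$, $k$ is interior to $\Sigma_1$, and $f$ is Schwartz with Fourier support in $\Sigma_2$. Multiplying the second term by a slowly varying band-limited cutoff in $x$ shows that each $w\in\mathcal W$ is a $[\,\cdot\,]_{p,\infty}$-limit of elements of $\mathcal B$. Lemma 2 and (3.2) now give the following.

> If $(w,h)\in\mathcal W\times\mathcal B$, then $K[w,h]$ is a $\|\cdot\|_{[m_0]}$-limit, uniformly in $V^0$, of operators $K[w',h']$ with $w',h'\in\mathcal B_+$. $\qquad(3.4)$

### 3.3. Covariant operators and martingales

Let $\sigma_x$ and $\theta_t$ denote the space and time shifts of the randomness. Consider bounded random operators satisfying $B_{x+y,x'+y}=e^{ik\cdot y}B_{xx'}\circ\sigma_y$, and let $\mathcal H_k$ be their completion in the norm $\|B\|_{\mathcal H}=\|B\delta_0\|_2$. The map $B\mapsto B\delta_0$ identifies every $\mathcal H_k$ with $L^2(\mathbb P;\ell^2)$, and operators of finite range are dense.

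Stationarity gives $\|B^*\|_{\mathcal H}=\|B\|_{\mathcal H}$. Hence multiplication on either side by a bounded $Y\in\mathcal H_0$ has norm at most $\operatorname{ess\,sup}\|Y\|$. In particular
$$\alpha_tB=U(0,t)\,(B\circ\theta_t)\,U(t,0)$$
is a unitary group. It is defined on all of $\mathcal H_k$ for integer $t$. For real $t$ it is defined on operators depending only on the fields $\xi,v',u$, and there we write $\alpha_t=e^{t\mathcal L}$.

Put $\tilde B=\Omega^*B\Omega$. For $n\geq0$ define increasing orthogonal projections and their increments by
$$\Pi_nB=\Omega\,(\mathbb E_n\tilde B)\,\Omega^*,\qquad\Delta_{n+1}=\Pi_{n+1}-\Pi_n.$$
Then $\Pi_n\uparrow1$. Directly from the definitions,
$$\widetilde{\alpha_nB}=W_n^*(\tilde B\circ\theta_n)W_n,\qquad W_n=(\Omega\circ\theta_n)^*U(n,0)\,\Omega=\Omega_n[V^n-V^0].\tag{3.5}$$
The point is that $W_n$ is $\mathcal F_n$-measurable, although $U(n,0)$ is not. It follows that $\alpha_1\Pi_n=\Pi_{n+1}\alpha_1$.

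If $Y=F'+e^{-\lambda}\alpha_1Y$, then $\Pi_1Y-\Pi_1F'=e^{-\lambda}\alpha_1\Pi_0Y$. Taking norms gives the energy inequality
$$\|\Delta_1Y\|_{\mathcal H}^2+(1-e^{-2\lambda})\|\Pi_0Y\|_{\mathcal H}^2\le2\operatorname{Re}\langle F',\Pi_1Y\rangle.\tag{3.6}$$
Finally, for $t\le n$, (3.1) gives
$$\|\Omega_t-\Omega_t[V^n-V^0]\|_{\mathcal H}\le\int_{-\infty}^t\|\xi^{>n}(0,s)\|_2\,ds\le C\langle n-t\rangle^{-4}.\tag{3.7}$$

## 4. Commutator estimates

### 4.1. Irreducibility of the scattering generators

This subsection is deterministic. Write $Q^{(2)}=Q\otimes1+1\otimes Q$. A *commutator seminorm* is one of
$$\mathsf n_A(Q)=\|[Q,A]\|_{\rm HS},\qquad\mathsf n_I(Q)=\|[Q^{(2)},I]\|,$$
where $A$ is a bounded operator on $\ell^2$ and $I$ is a bounded operator on $\ell^2\otimes\ell^2$. Put $N_a(\mathsf n)=\sup_b\langle b\rangle^{-a}\mathsf n(e_b)$, the supremum being over bonds.

For distinct $x,y,x'$ we have $e_{xx'}=[e_{xy},e_{yx'}]$. The Jacobi identity then gives $\mathsf n(e_{xx'})\le4(\mathsf n(e_{xy})+\mathsf n(e_{yx'}))$. Repeatedly bisecting a shortest path of bonds, we get $\mathsf n(e_{xy})\le C(\langle x\rangle\langle y\rangle)^{a+3}N_a(\mathsf n)$ for $x\ne y$. Since also $e_{xx}-e_{00}=[e_{x0},e_{0x}]$,
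$$\mathsf n(Q)\le C_a\|Q\|_{[a+d+4]}\,N_a(\mathsf n)\qquad\text{if }\operatorname{tr}Q=0.\tag{4.1}$$
For $\mathsf n_A$ the trace condition is unnecessary, by the Leibniz rule applied to $e_{00}=e_{0\zeta}e_{\zeta0}$.

Write $N(A)=N_d(\mathsf n_A)$. From $(A-A_{00})\delta_x=[A,e_{x0}]\delta_0$ we also obtain
$$\|(A-A_{00})\psi\|\le C\|\Lambda^{m_0}\psi\|\,N(A),\qquad|\operatorname{tr}QA|\le C\|Q\|_{[m_0]}N(A)\ \text{ if }\operatorname{tr}Q=0.\tag{4.2}$$

We measure the growth of the potential by
$$|V^0|_*=\sup_{x,n}\frac{\|V^0(x,\cdot)\|_{L^2[n,n+1]}}{\log(2+|x|+|n|)}.$$

**Lemma 3.** *For all $M,\varepsilon>0$ there are a constant $C$ and finitely many pairs $(w_i,h_i)\in\mathcal W\times\mathcal B$ with the following property. Whenever $|V^0|_*\le M$, every commutator seminorm satisfies*
$$\mathsf n(e_{0\zeta})\le C\sum_i\mathsf n(K[w_i,h_i])+\varepsilon N_d(\mathsf n)\qquad(\zeta\in\mathcal Z).$$

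*Proof.* Put $r=2m_0+1$ and $m=r+d+4$. Let $\delta>0$ be small, depending only on $T$ and $d$.

*Step 1: isolating a bond.* A trigonometric polynomial that vanishes on $\Sigma_1$ is zero. So the functionals $\gamma\mapsto\gamma(x,0)$ are linearly independent on $\mathcal B$. By Baire's theorem there is $\gamma\in\mathcal B$, with $|\gamma|\le1$, such that the numbers $s_{xy}=\gamma(x,0)-\gamma(y,0)$, indexed by bonds, are distinct and non-zero.

For $j\in\mathbb Z$ put $Q_j=i[e^{ij\gamma(0)}Te^{-ij\gamma(0)},\gamma(0)]$, where $\gamma(t)=\gamma(\cdot,t)$. Its entries are $-iT_{xy}s_{xy}e^{ijs_{xy}}$. The $s_{xy}$ lie in $[-2,2]$ and decay rapidly, so each is isolated from the others. On this set of values, the indicator of $s_{0\zeta}$ is a uniform limit of trigonometric polynomials. Hence for each $\zeta$ there is a finite sum with
$$\Big\|e_{0\zeta}-\sum_jc_jQ_j\Big\|_{[m]}\le\delta.\tag{4.3}$$

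*Step 2: a superoscillating field.* Choose $k_1\in2\pi\mathbb Q^d$ interior to $\Sigma_1$, with $k_1\cdot\zeta\notin2\pi\mathbb Z$ for all $\zeta\in\mathcal Z$. For a generic phase $c$, the periodic function $\cos(k_1\cdot x+c)$ takes different values at the two ends of every bond. These differences are bounded away from zero.

Let $a$ be a large integer depending only on $d$. Let $\ell$ be an integer tending to infinity, and put $\eta=\ell^{-4}$. We claim that there is a Schwartz function $f$, with Fourier support in $\Sigma_2$, such that
$$\int_{-\ell}^\ell\big|f-\ell^a1_{\mathbb R\setminus[0,\eta]}\big|\,dt\le\frac1\ell,\qquad|f(t)|\le|t|^{-a}\ \text{ for }|t|\ge\rho,\tag{4.4}$$
where $\rho$ is a fixed power of $\ell$.

Modify the step function on a set of measure $\ell^{-a-2}$ to get $f_*$, with $0\le f_*\le\ell^a$ and Lipschitz constant $C\ell^{2a+2}$. By Jackson's theorem, some polynomial $P$ of degree $n=\ell^{2a+7}$ is within $\ell^{-3}$ of $e^{-i\omega_0t}f_*$ on $[-\ell,\ell]$. Let $\chi$ be a real even Schwartz function with $|\chi|\le\chi(0)=1$ and Fourier support in $\Sigma_2-\omega_0$. Put
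$$f(t)=e^{i\omega_0t}P(t)\,\chi(t/4n)^{4n}.$$
On $[-\ell,\ell]$ the last factor is $1+O(\ell^2/n)$, which gives the first bound in (4.4). For $|t|\ge\rho:=n^3$, Chebyshev's growth bound for polynomials gives $|P(t)|\le2\ell^a|t|^n$, while $|\chi(t/4n)|\le|t|^{-1/2}$. This gives the second bound.

Set $w_*=\operatorname{Re}(f(t)e^{i(k_1\cdot x+c)})$ and $\Gamma=\Omega_0[w_*]$. Apply (2.1) on $[-\rho,0]$ and Duhamel's formula on $(-\infty,-\rho]$. This gives
$$\|\Lambda^{m'}\Gamma^\#\Lambda^{-m'}\|\le C\rho^{2m'}\qquad(m'\le m).\tag{4.5}$$

*Step 3: freezing the hopping.* For $|x_0|\le e^\ell$, let $\dot\gamma_{x_0}$ be the time derivative of $\gamma$, translated to $x_0$. Put $K_{j,x_0}=K[w_*+j\dot\gamma_{x_0},\dot\gamma_{x_0}]$. This operator is traceless, because $\int\dot\gamma\,dt=0$. We claim that, with the weights and $Q_j$ centered at $x_0$,
$$\|\Gamma K_{j,x_0}\Gamma^*+\eta Q_j\|_{[m]}\le C_{M,j}\,\eta/\ell.\tag{4.6}$$
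Translate so that $x_0=0$. Then $\|V^0(x,\cdot)\|_{L^2[n,n+1]}\le C\ell\langle x\rangle$ for $|n|\le\ell+1$. Define
$$\Theta_j(t)=\int_0^t(V^0+w_*)\,ds+j\gamma(t),\qquad T_j(t)=e^{i\Theta_j(t)}Te^{-i\Theta_j(t)},\qquad Q_j(t)=i[T_j(t),\gamma(t)].$$
Let $U_j$ be the propagator of $T_j$, and let $Z_j(t)=\lim_{s\to-\infty}U_j(t,s)U_0(s,0)$. Then $\Omega_t[w_*+j\dot\gamma]=e^{-i\Theta_j(t)}Z_j(t)\Gamma$. Integrating by parts in $t$,
$$\Gamma K_{j,0}\Gamma^*=-\int Z_j(t)^*Q_j(t)Z_j(t)\,dt.\tag{4.7}$$
Both $Q_j(t)$ and $T_j(t)-T_0(t)$ decay rapidly in space and time, uniformly in $\ell$. Therefore $\|\Lambda^mZ_j(t)^\#\Lambda^{-m}\|\le C\langle t\rangle^m$, and the times $|t|>\ell$ contribute at most $C\ell^{-10}$ to (4.7).

On each of the intervals $[-\ell,0]$ and $[\eta,\ell]$, the phase of $T_j(t)_{xy}$ is the sum of two terms. One is linear, with slope at least $\ell^a/C$ in absolute value. The other has total variation at most $C\ell^2\langle x\rangle$. So for $s,t$ in the same interval, integration by parts shows that $Y(t)=\int_s^tT_j$ satisfies $|Y(t)_{xy}|\le C\ell^{2-a}\langle x\rangle$. In the same way, the integral of $Q_j(t)$ over either interval has $\|\cdot\|_{[m+1]}$ norm at most $C\ell^{2-a}$.

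Write $O(s)$ for an operator $Y'$ with $\|\Lambda^mY'^\#\Lambda^{-m-1}\|\le Cs$. The identity
$$U_j(t,s)=1-iY(t)U_j(t,s)+\int_s^tY(t')T_j(t')U_j(t',s)\,dt'$$
shows that $U_j(t,s)=1+O(\ell^{m+4-a})$ on these intervals. Take $a$ large and use Duhamel's formula for times before $-\ell$. We find
$$Z_j(t)=\begin{cases}1+O(\ell^{-10}),&-\ell\le t\le0,\\1+O(\eta),&0\le t\le\eta,\\Z_j(\eta)+O(\ell^{-10}),&\eta\le t\le\ell.\end{cases}$$
Thus the two frozen intervals also contribute at most $C\ell^{-10}$ to (4.7). On $[0,\eta]$ we have $|\Theta_j(x,t)-\Theta_j(x,0)|\le C\langle x\rangle/\ell$, so that $\|Q_j(t)-Q_j\|_{[m+1]}\le C/\ell$. This proves (4.6).

*Step 4: conclusion.* The seminorm $\mathsf n'(Q)=\mathsf n(\Gamma^*Q\Gamma)$ is again a commutator seminorm. Let $\mathcal D=\sum_{j,x_0}\mathsf n(K_{j,x_0})$, a finite sum.

Suppose the bond $b$ starts at $x_0$ with $|x_0|\le e^\ell$. By (4.3) and (4.6), for large $\ell$ the operator $e_b+\eta^{-1}\sum_jc_j\Gamma K_{j,x_0}\Gamma^*$ is traceless, with centered norm at most $2\delta$. So (4.1), centered at $x_0$, gives
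$$\mathsf n'(e_b)\le C_\ell\mathcal D+C\delta\langle b\rangle^rN_r(\mathsf n').$$
For every other bond, (4.1) and (4.5) give
$$\mathsf n'(e_b)\le C\rho^{4m_0}\langle b\rangle^{2m_0}N_d(\mathsf n)\le C\rho^{4m_0}e^{-\ell}\langle b\rangle^rN_d(\mathsf n).$$
We fix $\delta$ so that $C\delta\le\frac12$. As $N_r(\mathsf n')$ is finite, it is then at most $2C_\ell\mathcal D+C\rho^{4m_0}e^{-\ell}N_d(\mathsf n)$. Finally,
$$\mathsf n(e_{0\zeta})=\mathsf n'(\Gamma e_{0\zeta}\Gamma^*)\le C\rho^{4m}N_r(\mathsf n').$$
Since $\rho$ is a power of $\ell$, the lemma follows for large $\ell$. ∎

### 4.2. The energy estimate

Let $F\in\mathcal H_k$ be bounded and non-random, and let $0<\lambda\le1$. Define
$$F_s=\int_0^se^{-\lambda t}\alpha_tF\,dt,\qquad B=F_\infty,\qquad A=\mathbb E_0\tilde B,$$
$$M_n=(\mathbb E_n-\mathbb E_{n-1})\tilde B,\qquad\kappa=\|M_1\|_{\mathcal H}+\|F\|.$$
No constant in this subsection depends on $F$, $k$ or $\lambda$. From $B=F_n+e^{-\lambda n}\alpha_nB$ and (3.5),
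$$M_{n+1}=\widetilde{\Delta_{n+1}F_n}+e^{-\lambda n}W_n^*(M_1\circ\theta_n)W_n,\qquad\text{so}\qquad\|M_n\|_{\mathcal H}\le n\kappa.\tag{4.8}$$

**Lemma 4.** *If $Q$ has size at most $s$, then*
$$\|\mathbb E_0[Q(\tilde B-A)]\|_2+\|\mathbb E_0[(\tilde B-A)Q]\|_2+\|\mathbb E_0\operatorname{tr}Q(\tilde B-A)\|_2\le Cs\kappa.$$

*Proof.* Put $\|M\|_\circ^2=\sum_x\langle x\rangle^{-2d}(\|M\delta_x\|^2+\|M^*\delta_x\|^2)$. Each of $\|QM\|_{\rm HS}$, $\|MQ\|_{\rm HS}$ and $|\operatorname{tr}QM|$ is at most $C\|Q\|_{[m_0]}\|M\|_\circ$. Moreover $\mathbb E\|M_n\|_\circ^2\le Cn^2\kappa^2$.

Expand $\tilde B-A=\sum_{n\geq1}M_n$. In the $n$th term we may replace $Q$ by $Q-Q^{n-1}$. The conditional Cauchy–Schwarz inequality then bounds that term by $Cs\kappa n^{-2}$. ∎

**Proposition 5.** $\|N(A)\|_2\le C\kappa$.

*Proof.* Let $\mathcal N=\|N(A)\|_2$, which is finite because $A$ is bounded. By stationarity,
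$$\mathcal N\le C\sum_{\zeta\in\mathcal Z}\|\mathsf n_A(e_{0\zeta})\|_2.\tag{4.9}$$

*Step 1: $A$ nearly commutes with the generators.* We show that for $(w,h)\in\mathcal W\times\mathcal B$ and $\varepsilon>0$,
$$\|\mathsf n_A(K[w,h])\|_2\le C_{w,h,\varepsilon}\,\kappa+\varepsilon\mathcal N.\tag{4.10}$$
By (3.4) and (4.1) we may assume $w,h\in\mathcal B_+$. Write $h=\sum h_z\phi_z$, $\partial_h=\sum h_z\,\partial/\partial g_z$ and $K=K[\xi^{>0},h]$. By (3.1),
$$\partial_h\Omega_t=-i\Omega_t\int_{-\infty}^t\Omega_s^*h(s)\Omega_s\,ds.$$
Since $\tilde B=\int_0^\infty e^{-\lambda t}\Omega_t^*F\Omega_t\,dt$, it follows that
$$\partial_h\tilde B=i[K,\tilde B]+Y,\qquad\|Y\|_{\rm HS}\le2\|F\|\int_0^\infty s\,\|h(s)\|_{\ell^2}\,ds.\tag{4.11}$$

Let $\chi\ge0$ be a smooth, compactly supported function of finitely many future variables, with $\mathbb E\chi=1$. Choose it to force $g_z$ close to the coefficient of $\phi_z$ in $w$, for all $z$ in a large finite set. Under $\chi\,d\mathbb P$, the analogue of $\mathcal G$ for $\xi^{>0}-w$ then has small moments. By (3.2) and (3.3), we can therefore make $\|\mathbb E_0(\chi K)-K[w,h]\|_{[m_0]}$ as small as we like, uniformly in $V^0$.

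Gaussian integration by parts gives $\mathbb E_0(\chi\,\partial_h\tilde B)=\mathbb E_0(\chi'\tilde B)$, where $\chi'$ is a centered function of finitely many future variables. For a fixed $n$ this equals $\mathbb E_0(\chi'M)$ with $M=M_1+\dots+M_n$. Distant translates of $\chi'$ are orthogonal. So stationarity and Bessel's inequality give
$$\mathbb E\|\mathbb E_0(\chi'M)\|_{\rm HS}^2=\sum_x\mathbb E\big\|\mathbb E_0\big((\chi'\circ\sigma_x)M\delta_0\big)\big\|^2\le C\|M\|_{\mathcal H}^2\le C\kappa^2.$$
With (4.11), this shows $\|\mathbb E_0[\chi K,\tilde B]\|_2\le C\kappa$. The operator $\chi K$ has finite size, so Lemma 4 lets us replace $\tilde B$ by $A$. Now (4.10) follows from (4.1).

*Step 2: large potentials carry little energy.* We show that
$$\big\|1_{\{|V^0|_*>M\}}\,\mathsf n_A(e_{0\zeta})\big\|_2\le\varepsilon_M(\kappa+\mathcal N),\qquad\varepsilon_M\to0\text{ as }M\to\infty.\tag{4.12}$$
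The operator $A$ is a function $A(V^0)$ of the potential $V^0$. Fix $\mathsf p\in\mathbb Z^d\times\mathbb R$, and let $h$ be plus or minus the covariance of the Gaussian field $V^0-u$ with its value at $\mathsf p$. Then $h$ decays rapidly away from $\mathsf p$, uniformly in $\mathsf p$.

Replacing $V^0$ by $V^0+h$ replaces $\Omega_t$ by $\Omega_t[\xi^{>0}+h]\,\Omega_0[h]^*$. Define the unitary operator
$$S=\lim_{t\to\infty}\Omega_t^*\,\Omega_t[\xi^{>0}+h]=1-i\int\Omega_t^*\,h(t)\,\Omega_t[\xi^{>0}+h]\,dt.$$
Then $\|\Omega_t[\xi^{>0}+h]-\Omega_tS\|_{\rm HS}\le\int_t^\infty\|h(s)\|_{\ell^2}ds$, and hence
$$A(V^0+h)=\Omega_0[h]\big(\mathbb E_0(S^*\tilde BS)+Y\big)\Omega_0[h]^*,\qquad\|Y\|_{\rm HS}\le C\langle\mathsf p\rangle\|F\|.$$
For some fixed $q$, both $S-1$ and $\Omega_0[h]-1$ have size at most $C\langle\mathsf p\rangle^q$. The approximants $S^n$ can be taken unitary, and
$$\mathbb E_0(S^*M_nS)=\mathbb E_0\big((S-S^{n-1})^*M_nS+(S^{n-1})^*M_n(S-S^{n-1})\big).$$
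So the proof of Lemma 4 gives $\|\mathbb E_0(S^*(\tilde B-A)S)\|_2\le C\langle\mathsf p\rangle^q\kappa$. The commutators of $A$ with $S$ and with $\Omega_0[h]$ are controlled by (4.1). Altogether,
$$\|A(V^0+h)-A(V^0)\|_2\le C\langle\mathsf p\rangle^q(\kappa+\mathcal N).$$
The Cameron–Martin formula, used with both signs of $h$, now yields
$$\mathbb E\big(e^{|V^0(\mathsf p)|}\,\mathsf n_A(e_{0\zeta})^2\big)\le C\langle\mathsf p\rangle^{2q}(\kappa+\mathcal N)^2.$$
By Jensen's inequality, $\exp\|f\|_{L^2[0,1]}\le e\int_0^1e^{|f|}$. Therefore
$$1_{\{|V^0|_*>M\}}\le e\sum_{x,n}(2+|x|+|n|)^{-M}\int_n^{n+1}e^{|V^0(x,t)|}\,dt,$$
and (4.12) follows.

*Step 3.* Choose $M$ so that $\varepsilon_M$ is small. On the event $|V^0|_*\le M$, apply Lemma 3 with a small $\varepsilon$. To each of the finitely many resulting pairs, apply (4.10) with a still smaller $\varepsilon$. Then (4.9) becomes $\mathcal N\le C\kappa+\frac12\mathcal N$. ∎

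**Corollary 6.** *Let $\beta=\mathbb E(B_{00}|\mathcal F_*)$.*

(a) *If $q$ is bounded and $\mathcal F_n$-measurable for some $n$, then $\|\mathbb E_0(q\,(B_{xy}-\delta_{xy}B_{00}))\|_2\le C_{q,x,y}\,\kappa$.*

(b) $\|(\Pi_0B)\delta_0-\beta\delta_0\|_2\le C\kappa$.

*Proof.* Lemma 4, (4.2) and Proposition 5 give
$$\|\mathbb E_0\operatorname{tr}Q\tilde B\|_2\le Cs\kappa\quad\text{for traceless }Q\text{ of size at most }s.\tag{4.13}$$
Taking $Q=q\,\Omega^*(e_{yx}-\delta_{xy}e_{00})\Omega$ proves (a).

For (b), apply (4.2) with $\psi=\Omega^*\delta_0$. Since $\mathcal G$ is independent of $A$, this gives $\|(\Pi_0B-A_{00})\delta_0\|_2\le C\kappa$. Next, (4.13) with $Q=\Omega^*e_{00}\Omega-e_{00}$ gives $\|A_{00}-\mathbb E_0B_{00}\|_2\le C\kappa$.

It remains to compare $\mathbb E_0B_{00}$ with $\beta$. For $z=(y,n)$ with $n\le0$, put $K_z(s)=U(0,s)\phi_z(s)U(s,0)$. Then
$$\frac{\partial B_{00}}{\partial g_z}=i\int_0^\infty\operatorname{tr}\big([e_{00},K_z(s)](B-F_s)\big)\,ds,\qquad\|F_s\|\le s\kappa.$$
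For each $q$, the norm $\|\phi_z(s)\Lambda^{-q}\|$ is at most $\langle y\rangle^{-q}$ times a rapidly decaying function of $s-n$. In the commutator, the factor $e_{00}$ absorbs the weight $\Lambda^q$. So by (3.2) and (3.3), the size of $\Omega^*[e_{00},K_z(s)]\Omega$ decays rapidly in $z$ and $s$. By (4.13), $\|\partial_{g_z}\mathbb E_0B_{00}\|_2\le C\kappa\langle z\rangle^{-d-1}$. The Gaussian Poincaré inequality gives $\|\mathbb E_0B_{00}-\beta\|_2\le C\kappa$. ∎

## 5. The diffusive limit and the proof of Theorem 1

Fix $k\ne0$ and let $J=i[T,k\cdot X]$.

### 5.1. Correctors

We regard a bounded $\mathcal F_*$-measurable function $f$ as the diagonal operator with entries $f\circ\sigma_x$. Put $\nabla f=(f\circ\sigma_\zeta-f)_{\zeta\in\mathcal Z}$. Duhamel's formula gives
$$\|\alpha_tf-f\circ\theta_t\|_{\mathcal H}\le C|t|\,\|\nabla f\|_2.\tag{5.1}$$
It also gives $\mathcal Lf=\partial_tf+i[T,f]$ when $f$ is differentiable along $\theta_t$.

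For $0<\nu\le1$ define
$$G^\pm=\int_0^\infty e^{-\nu t}\alpha_{\pm t}J\,dt,\qquad\bar G=\int_0^1\alpha_tG^+\,dt.$$
Then $(\nu\mp\mathcal L)G^\pm=J$. The integral in (2.2) is $D_\nu=\langle J,G^\pm\rangle=\nu\|G^\pm\|_{\mathcal H}^2$.

**Lemma 7.** *We have $D_\nu\le C$. For $G=G^-$ and for $G=\bar G$, we have $\nu|\langle G,f\rangle|\le C\|\nabla f\|_2$.*

*Proof.* Apply §4.2 with $F=J$ and $\lambda=\nu$, so that $B=G^+$. Corollary 6 gives $\|\Pi_1B-\beta\|_{\mathcal H}+\|\nabla\beta\|_2\le C\kappa$. Since $J$ has zero diagonal, (5.1) gives $|\langle\alpha_tJ,\beta\rangle|\le C\kappa$ for $0\le t\le1$. Hence (3.6) yields $\|M_1\|_{\mathcal H}^2\le C\kappa$, so $\kappa\le C$.

By Corollary 6(a), $\|\mathbb E(G^+_{\zeta0}|\mathcal F_*)\|_2\le C$ for $\zeta\in\mathcal Z$. In particular $D_\nu\le C$. The same bound holds for $G^-$, because the time-reversed model satisfies our assumptions with the same $\mathcal F_*$.

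Let $f'=\nu\int_0^\infty e^{-\nu t}f\circ\theta_{\mp t}\,dt$. From $0=\langle J,f'\rangle=\langle G^\pm,(\nu\pm\mathcal L)f'\rangle$ we obtain
$$\nu|\langle G^\pm,f\rangle|=|\langle G^\pm,[T,f']\rangle|\le C\|\nabla f'\|_2\le C\|\nabla f\|_2.$$
The bound for $\bar G$ follows from this and (5.1). ∎

Put $\mathsf M(t)=\mathbb E\|(k\cdot X)U(t,0)\delta_0\|^2=\|\int_0^t\alpha_sJ\,ds\|_{\mathcal H}^2$. The spectral theorem gives
$$\mathsf M(t)\le5tD_{1/t}\le Ct,\qquad\int_0^\infty e^{-\nu t}\mathsf M(t)\,dt=2D_\nu/\nu^2.\tag{5.2}$$

### 5.2. The mean

Fix $\mu>0$. For small $\epsilon>0$, apply §4.2 with
$$\lambda=\mu\epsilon^2,\qquad\Phi=e^{i\epsilon k\cdot X},\qquad F=\lambda\Phi.$$
From now on $B,A,M_n,\kappa,\beta$ refer to this choice. Constants may depend on $k$ and $\mu$.

We have $\|B\|\le1$ and $\mathcal LB=\lambda(B-\Phi)$. By (3.6), $\kappa\le C\epsilon$. Corollary 6(a) then gives $\|\nabla\beta\|_2\le C\epsilon$.

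Take any sequence $\epsilon\to0$. Pass to a subsequence along which $m_\epsilon=\mathbb EB_{00}$ converges to some $m$, $\epsilon^{-1}\nabla\beta$ converges weakly to some $\Xi$, and $B$ converges weak-$*$. All limits in $\epsilon$ are taken along this subsequence.

By Corollary 6(a), the weak-$*$ limit of $B$ is a random scalar that is invariant under space shifts. It is also invariant under time shifts, since $\|\alpha_tB-B\|\le2\lambda|t|$. The field $(\xi,v')$ is mixing and $u$ is ergodic, so this scalar is constant. Thus, weakly,
$$B\delta_0\rightharpoonup m\delta_0,\qquad\beta\rightharpoonup m.\tag{5.3}$$

For $G=G^-$ or $\bar G$, Lemma 7 says that the functionals $\nabla f\mapsto\nu\langle G,f\rangle$ are bounded uniformly in $\nu$. They tend to zero on each fixed gradient, because $\nu\|G\|_{\mathcal H}\le C\nu^{1/2}$. So they tend to zero on $\Xi$, which lies in the closure of the gradients. That is,
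$$\lim_{\nu\to0}\,\lim_{\epsilon\to0}\ \epsilon^{-1}\nu\langle G,\beta\rangle=0.\tag{5.4}$$

**Lemma 8.** *The limit $D(k)=\lim_{\nu\downarrow0}D_\nu$ exists and is positive, and $m=\mu/(\mu+D(k))$.*

*Proof.* Write $G=G^-$. We first show that
$$\limsup_{\epsilon\to0}\ \epsilon^{-1}|\langle G\Phi,B\rangle-\langle G,\beta\rangle|\le C\nu^{-1/2}.\tag{5.5}$$
Expand
$$\langle G\Phi,B\rangle=\langle G\Phi,\Pi_0B\rangle+\sum_{n\ge0}\langle(1-\Pi_n)(G\Phi),\Delta_{n+1}B\rangle.$$
By Corollary 6(b), the first term is $\langle G,\beta\rangle+O(\epsilon\nu^{-1/2})$.

For the sum, let $\tilde G^n$ and $\tilde\Phi^n$ be obtained from $\tilde G=\int_0^\infty e^{-\nu t}\Omega_{-t}^*J\Omega_{-t}\,dt$ and $\tilde\Phi$ by deleting $\xi^{>n}$. By (3.7), both $\|\tilde G-\tilde G^n\|_{\mathcal H}$ and $\|\tilde\Phi-\tilde\Phi^n\|_{\mathcal H}$ are at most $C\langle n\rangle^{-3}$. The second norm also tends to zero with $\epsilon$. Now
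$$\|(1-\Pi_n)(G\Phi)\|_{\mathcal H}\le C\langle n\rangle^{-3}+\nu^{-1}\|J\|\,\|\tilde\Phi-\tilde\Phi^n\|_{\mathcal H},$$
and $\|\Delta_{n+1}B\|_{\mathcal H}\le C(n+1)\epsilon$. Dominated convergence gives (5.5).

Next, $\mathcal L\Phi=i\epsilon J_\epsilon\Phi$, where $(J_\epsilon)_{xy}=\epsilon^{-1}T_{xy}(1-e^{i\epsilon k\cdot(x-y)})=J_{xy}+O(\epsilon)$. Pair the equation $\mathcal LB=\lambda(B-\Phi)$ with $\Phi$, and use Corollary 6(a) to replace $J_\epsilon$ by $J$. This gives
$$\mu(m_\epsilon-1)=i\epsilon^{-1}\langle J\Phi,B\rangle+O(\epsilon).$$
Substitute
$$J\Phi=\nu G\Phi+\mathcal L(G\Phi)-i\epsilon\,GJ_\epsilon\Phi.$$
The middle term contributes $O(\epsilon/\nu)$, since $\|\mathcal LB\|\le2\lambda$. By (5.3), the contribution of the last term tends to $-mD_\nu$. By (5.4) and (5.5), the contribution of the first term vanishes when $\epsilon\to0$ and then $\nu\to0$. Therefore
$$\mu(m-1)+mD_\nu\to0\qquad(\nu\to0).$$
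As $D_\nu$ is bounded, $m\ne0$. So $D_\nu$ converges, and $m=\mu/(\mu+D(k))$.

Suppose that $D(k)=0$. Then $m=1$, and Corollary 6(b) gives $\|\Pi_0B\|_{\mathcal H}\to1$. Now (3.6) gives $\|M_1\|_{\mathcal H}^2=o(\lambda)$, so $\kappa=o(\epsilon)$. But Corollary 6(a) gives
$$|e^{i\epsilon k\cdot\zeta}-1|\,|m_\epsilon|=|\mathbb E(B_{\zeta\zeta}-B_{00})|\le C\kappa.$$
Hence $k\cdot\zeta=0$ for every $\zeta\in\mathcal Z$, contradicting Assumption 1. ∎

Since $D(k)$ is a limit of quadratic forms, $D(k)=k\cdot Dk$ for a positive definite matrix $D$. This proves (2.2).

### 5.3. Self-averaging

**Lemma 9.** *We have $\|A-m\Phi\|_{\mathcal H}\to0$. There is an $\mathcal F_1$-measurable $\mathsf d\in\mathcal H_0$, with $\mathbb E_0\mathsf d=0$, such that $\|\epsilon^{-1}M_1-\mathsf d\Phi\|_{\mathcal H}\to0$.*

*Proof.* Let $B'=(1+i\epsilon G^+)\Phi$ and $Y=B-mB'$. Put $\bar J=\int_0^1\alpha_tJ\,dt$. We have $\alpha_1G^+-G^+=\nu\bar G-\bar J$, and the Dyson series gives $\alpha_1\Phi=(1+i\epsilon\bar J+O(\epsilon^2))\Phi$. It follows that
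$$Y-e^{-\lambda}\alpha_1Y=(i\epsilon m\nu\bar G+\epsilon^2R_\epsilon)\Phi,$$
where, for fixed $\nu$, $R_\epsilon$ converges in norm as $\epsilon\to0$.

By (3.2), $\|\tilde\Phi-\Phi\|_{\mathcal H}\le C\epsilon$. With Corollary 6(b) this gives
$$(\Pi_1Y)\delta_0=(\beta-m)\delta_0-i\epsilon m\,\Pi_1(G^+\Phi)\delta_0+O(\epsilon),$$
with an error that is uniform in $\nu$.

Insert these formulas in (3.6) and divide by $\epsilon^2$. The term containing $R_\epsilon$ tends to zero by (5.3). Since $\langle\bar G,1\rangle=0$, the remaining terms on the right are at most
$$2\epsilon^{-1}\nu|\langle\bar G,\beta\rangle|-2m^2\nu\operatorname{Re}\langle\bar G\Phi,\Pi_1(G^+\Phi)\rangle+C\nu^{1/2}.$$
The middle term would be non-positive with $G^+$ in place of $\bar G$. Since $\|\bar G-G^+\|_{\mathcal H}\le\|\mathcal LG^+\|_{\mathcal H}\le C$, it is at most $C\nu^{1/2}$. By (5.4),
$$\lim_{\nu\to0}\limsup_{\epsilon\to0}\big(\epsilon^{-1}\|\Delta_1Y\|_{\mathcal H}+\|\Pi_0Y\|_{\mathcal H}\big)=0.$$
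For fixed $\nu$, the vector $\epsilon^{-1}(\tilde B'-1)\delta_0$ converges in $L^2$ to $i\Omega^*(k\cdot X+G^+)\Omega\delta_0$. Hence $A\delta_0\to m\delta_0$, and $\epsilon^{-1}M_1\delta_0$ is a Cauchy sequence. ∎

**Lemma 10.** *The Cesàro means of $\mathbb E\|W_n\delta_0\|_{\ell^\infty}^2$ tend to zero.*

*Proof.* Consider random operators on $\ell^2\otimes\ell^2$ that are covariant under simultaneous translation of both factors, with squared norm $\sum_y\mathbb E\|I(\delta_0\otimes\delta_y)\|^2$. Define $\alpha_n$, $\tilde I$ and $\Pi_n$ as in §3.3, using tensor squares of the unitaries. The operator $P=\sum_xe_{xx}\otimes e_{xx}$ has norm one, and
$$\langle P,\alpha_nP\rangle=\mathbb E\sum_x|U(n,0)_{x0}|^4.$$
By the mean ergodic theorem, $I_L=L^{-1}\sum_{n<L}\alpha_nP$ converges to an invariant operator $I$ with $\|I\|\le1$. We show that $I=0$.

By invariance, the norm of $\Pi_nI$ does not depend on $n$. Since $\Pi_n\uparrow1$, $\tilde I$ is $\mathcal F_0$-measurable. As in (4.11), $\partial_h\tilde I_L=i[K^{(2)},\tilde I_L]+O(1/L)$ in operator norm. Integrate by parts against the function $\chi$ from the proof of Proposition 5, and let $L\to\infty$. This gives
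$$i[(\mathbb E_0\chi K)^{(2)},\tilde I]=\mathbb E_0(\chi'\tilde I)=0.$$
Concentrating $\chi$ and using (3.4), we find that $\tilde I$ almost surely commutes with $K[w,h]^{(2)}$, for each $(w,h)\in\mathcal W\times\mathcal B$.

Almost surely $|V^0|_*<\infty$. So Lemma 3 and covariance show that $\tilde I$ commutes with $e_b^{(2)}$ for every bond, and hence with every $e_{xy}^{(2)}$, $x\neq y$. For $y\ne0,x$ we have $\delta_0\otimes\delta_x=e_{xy}^{(2)}(\delta_0\otimes\delta_y)$. Therefore
$$\|\tilde I(\delta_0\otimes\delta_x)\|\le2\|\tilde I(\delta_0\otimes\delta_y)\|.$$
The right side is square summable in $y$, so $I=0$.

This proves the lemma with $U(n,0)$ in place of $W_n$. To pass to $W_n=(\Omega\circ\theta_n)^*U(n,0)\Omega$, approximate first the right factor and then the left factor in $\mathcal H_0$ by bounded operators of finite range. The errors are uniform in $n$. ∎

**Lemma 11.** *For every $\psi_0\in\ell^2$, $\langle\psi_0,B\psi_0\rangle\to m\|\psi_0\|^2$ in $L^2(\mathbb P)$.*

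*Proof.* Since $\|\tilde B\|\le1$ and $\Omega$ does not depend on $\epsilon$, it suffices to show that $\tilde B_{xy}\to m\delta_{xy}$ in $L^2$. By Lemma 9, $A_{xy}\to m\delta_{xy}$. It remains to prove that $\sum_{n\ge0}\mathbb E|(M_{n+1})_{xy}|^2\to0$, for which we use (4.8).

By (3.7), $\|\Delta_{n+1}F_n\|_{\mathcal H}\le C\lambda\int_0^ne^{-\lambda t}\langle n-t\rangle^{-4}dt$. The squares of these numbers sum to $O(\lambda)$.

For the other term in (4.8), fix $\delta>0$. Approximate $\mathsf d$ within $\delta$ by a bounded operator $\mathsf d'\in\mathcal H_0$ of finite range. We can arrange that $\mathbb E_0\mathsf d'=0$, and that $\mathsf d'\delta_0$ depends only on $\mathcal F_0$ and on finitely many $g_{y,1}$. By Lemma 9, replacing $M_1$ by $\epsilon\mathsf d'\Phi$ changes the sum of squares by terms of order
$$\epsilon^2\sum_ne^{-2\lambda n}(\delta^2+o(1))\le C\delta^2+o(1).$$
Conditionally on $\mathcal F_n$, the operator $W_n$ is fixed. The columns of $\mathsf d'\circ\theta_n$ are then centered, and independent when far apart. Hence
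$$\mathbb E\big|\langle W_n\delta_x,(\mathsf d'\circ\theta_n)\Phi W_n\delta_y\rangle\big|^2\le C_\delta\,\mathbb E\|W_n\delta_0\|_{\ell^\infty}^2.$$
By Lemma 10, $\epsilon^2\sum_ne^{-2\lambda n}\mathbb E\|W_n\delta_0\|_{\ell^\infty}^2\to0$. Letting $\delta\to0$ finishes the proof. ∎

### 5.4. Proof of Theorem 1

The limit $m$ does not depend on the subsequence, so Lemma 11 holds as $\epsilon\to0$ without restriction. By unitarity, it suffices to prove (1.2) for normalized $\psi_0$ of finite support. Let
$$f_\epsilon(t)=\sum_xe^{i\epsilon k\cdot x}|\psi_{t/\epsilon^2}(x)|^2=\langle\psi_0,(\alpha_{t/\epsilon^2}\Phi)\psi_0\rangle.$$
Lemmas 8 and 11 say that for every $\mu>0$,
$$\int_0^\infty e^{-\mu t}f_\epsilon(t)\,dt\to\frac1{\mu+k\cdot Dk}\quad\text{in }L^2(\mathbb P).$$
We have $|f_\epsilon|\le1$, and the exponentials span a dense subspace of $L^1(0,\infty)$. So $\int gf_\epsilon\to\int g(t)e^{-tk\cdot Dk}dt$ in $L^2(\mathbb P)$ for every $g\in L^1$. By (5.2),
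$$\|f_\epsilon(t+s)-f_\epsilon(t)\|_2\le C\|\alpha_{s/\epsilon^2}\Phi-\Phi\|_{\mathcal H}\le C\epsilon\,\mathsf M(s/\epsilon^2)^{1/2}\le C\sqrt s.$$
Taking $g$ concentrated near $t$ proves (1.2).

For the second moments, note that $|\mathsf M(t+s)^{1/2}-\mathsf M(t)^{1/2}|\le\mathsf M(s)^{1/2}\le C\sqrt s$. The functions $t\mapsto\mathsf M(\tau t)/\tau$ are therefore locally equicontinuous and bounded by $Ct$. By (5.2), their Laplace transforms converge to $2k\cdot Dk/\nu^2$. Hence $\mathsf M(t)/t\to2k\cdot Dk$.

Thus for $\psi_0=\delta_0$ the averaged law of $x/\sqrt t$ converges to the Gaussian with covariance $2D$, together with its second moments. So $|x|^2/t$ is uniformly integrable under these laws. By the Cauchy–Schwarz inequality, the same holds for every $\psi_0$ of finite support. Finally, (1.2) and Fourier inversion give the convergence of $\sum_xf(x/\sqrt t)|\psi_t(x)|^2$ in $L^1(\mathbb P)$ for $f\in C_c^\infty(\mathbb R^d)$. Truncating $x_ix_j$ yields (2.3). ∎

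## References

1. A. Amir, Y. Lahini and H. B. Perets, *Classical diffusion of a quantum particle in a noisy environment*, arXiv:0902.0890.
2. M. V. Berry, *Faster than Fourier*, in Quantum Coherence and Reality, World Scientific, 1994.
3. R. P. Boas, *Entire Functions*, Academic Press, 1954.
4. M. Brin, *Topological transitivity of one class of dynamic systems and flows of frames on manifolds of negative curvature*, Funct. Anal. Appl. 9 (1975).
5. W. De Roeck and J. Fröhlich, *Diffusion of a massive quantum particle coupled to a quasi-free thermal medium*, arXiv:0906.5178.
6. W. De Roeck, J. Fröhlich and A. Pizzo, *Quantum Brownian motion in a simple model system*, arXiv:0810.4537.
7. W. De Roeck and A. Kupiainen, *Diffusion for a quantum particle coupled to phonons in $d\ge3$*, arXiv:1107.4832.
8. D. Dolgopyat, *On mixing properties of compact group extensions of hyperbolic systems*, Israel J. Math. 130 (2002).
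9. L. Erdős, M. Salmhofer and H.-T. Yau, *Quantum diffusion of the random Schrödinger evolution in the scaling limit*, Acta Math. 200 (2008).
10. Y. Gao, *Quantum diffusion at fixed weak disorder in the three-dimensional Anderson model*, arXiv:2612.44282.
11. M. I. Gordin, *The central limit theorem for stationary processes*, Soviet Math. Dokl. 10 (1969).
12. Y. Kang and J. Schenker, *Diffusion of wave packets in a Markov random potential*, J. Stat. Phys. 134 (2009).
13. C. Kipnis and S. R. S. Varadhan, *Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions*, Comm. Math. Phys. 104 (1986).
14. A. A. Ovchinnikov and N. S. Erikhman, *Motion of a quantum particle in a stochastic medium*, Sov. Phys. JETP 40 (1975).
15. C.-A. Pillet, *Some results on the quantum dynamics of a particle in a Markovian potential*, Comm. Math. Phys. 102 (1985).
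16. J. Schenker, *Diffusion in the mean for an ergodic Schrödinger equation perturbed by a fluctuating potential*, arXiv:1406.4932.
17. J. Schenker, F. Z. Tilocco and S. Zhang, *Diffusion in the mean for a periodic Schrödinger equation perturbed by a fluctuating potential*, arXiv:1901.06598.
18. Ya. G. Sinai, *Gibbs measures in ergodic theory*, Russian Math. Surveys 27 (1972).
19. L. Tartar, *The General Theory of Homogenization*, Springer, 2009.
20. S. Tcheremchantsev, *Transport properties of Markovian Anderson model*, Comm. Math. Phys. 196 (1998).
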